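# Weak approximation for quadratic points on quartic del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rational points are dense in the Brauer–Manin set of the symmetric square of every locally soluble quartic del Pezzo surface over a number field. Assuming finiteness of Tate–Shafarevich groups, we also prove a local–global principle for 2-torsion Brauer classes on the line with a single pole of degree 5.

## 1. Introduction

Let $X\subset\mathbb P^4_k$ be a smooth intersection of two quadrics over a number field $k$. Its symmetric square is birational to the fourfold $\mathcal G\to\mathbb P^1$ of lines on the quadrics containing $X$. Thus $\mathcal G(k)\neq\emptyset$ exactly when $X$ has a point over a quadratic extension. A conjecture of Colliot-Thélène predicts that $\mathcal G(k)$ is dense in $\mathcal G(\mathbb A_k)^{\rm Br}$.

**Theorem 1.1.** *If $X$ has points over every completion of $k$, then $\mathcal G(k)$ is nonempty and dense in $\mathcal G(\mathbb A_k)^{\rm Br}$.*

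Part of this survives when $X$ lacks local points. Call $X$ *isotropic* if every singular quadric containing it has a smooth point over its field of definition. By the Hasse–Minkowski theorem, locally soluble surfaces are isotropic. Let $\Sigma$ be the set of places $v$ with $X(k_v)=\emptyset$.

**Theorem 1.2.**

1. *If $X$ is isotropic, then $\mathcal G(k)\ne\emptyset$.*
2. *If $\mathcal G(k)\neq\emptyset$ and $\operatorname{Br}X=\operatorname{Br}_0X$, then $\mathcal G(k)$ is dense in $\prod_{v\notin\Sigma}\mathcal G(k_v)$.*

For our last result, say that $k$ satisfies (H) if the Hasse principle holds for quartic del Pezzo surfaces over $k$ whose characteristic quintic is irreducible. Morgan and Skorobogatov [MS] prove (H) assuming that the Tate–Shafarevich groups of Jacobians of genus 2 curves over number fields are finite.

**Theorem 1.3.** *Assume that $k$ satisfies* (H). *Let $\alpha\in\operatorname{Br}(k(T))[2]$ be ramified at exactly one closed point of $\mathbb P^1_k$, of degree $5$. Suppose that for each place $v$ we are given $t_v\in k_v$ at which $\alpha$ is defined and vanishes. Then there is $t\in k$ with $\alpha(t)=0$ that is arbitrarily close to $t_v$ at any finite set of places.*

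Taking $\alpha$ to be the class of the generic fiber of $\mathcal G$ gives the following.

**Corollary 1.4.** *If $k$ satisfies* (H) *and the characteristic quintic of $X$ is irreducible, then $\mathcal G(k)$ is nonempty and dense in $\mathcal G(\mathbb A_k)$.*

These results fall short of the full conjecture. We do not construct quadratic points unconditionally on non-isotropic surfaces, and we do not prove the Hasse principle for $X$ itself.

### 1.1. Earlier work

Creutz and Viray [CV1] showed that $X$ has index dividing $2$, and asked whether it always has a quadratic point. They later found counterexamples explained by a Brauer–Manin obstruction on $\mathcal G$ [CV2]. In $\mathbb P^n$ with $n\ge5$, quadratic points always exist, by work of Colliot-Thélène [CT].

Under Schinzel's hypothesis, the Brauer–Manin obstruction controls weak approximation on every Severi–Brauer pencil (Serre; see [CTSD]). Salberger and Skorobogatov [SS] treated conic bundles with five degenerate fibers unconditionally. The pencils considered here also have five degenerate fibers, but their generic fiber can have index $4$.

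Our main geometric input is that the universal torsor of $X$ has one apparent double point. This is due to Tschinkel and Zhang [TZ], who use it to show that such torsors are rational when they have a point. We include a direct proof. Theorem 1.2(1) is a short deduction from this property and [CV1].

### 1.2. Outline of the proofs

Sections 2 and 3 produce a first quadratic point.

In Section 4 we move this point in two ways. If we fix its quadratic field, the theorem of Salberger and Skorobogatov lets us change the quadric containing its secant line. If we fix the quadric, weak approximation on $\mathbb P^3$ lets us change the field. Alternating these moves proves Theorems 1.1 and 1.2(2).

In Section 5 we reduce Theorem 1.3 to an intersection of three quadrics in $\mathbb P^9$. We find a split quadric containing it, whose maximal linear subspaces cut out quartic del Pezzo surfaces to which (H) applies.

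### Notation and known results

All fields have characteristic $0$. Let $\mathcal Q_t$, for $t\in\mathbb P^1$, be the quadrics containing $X$, and let $\mathscr S\subset\mathbb P^1$ parametrize the singular ones. For $s\in\mathscr S$, let $\varepsilon_s$ be the discriminant of the rank $4$ quadric $\mathcal Q_s$.

Let $\mathcal G^\circ\subset\mathcal G$ be the open set of pairs $(t,\ell)$ such that $\mathcal Q_t$ is smooth and $\ell\cap X$ is étale of degree $2$. A point $y\in\mathcal G^\circ(F)$ gives a quadratic étale $F$-algebra $K_y$ and a point $x_y\in X(K_y)$.

We use the following facts. The first four are from [CV1].

* **(F1)** Away from $\mathscr S$, the map $\pi\colon\mathcal G\to\mathbb P^1$ is smooth and its fibers are Severi–Brauer threefolds. The class of the generic fiber has order dividing $2$ and residues $\varepsilon_s$. The variety $\mathcal G$ has points over every local field (Section 4).
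* **(F2)** If $X$ is isotropic over a field $F$, then $\operatorname{Br}F\to\operatorname{Br}X$ is injective (Lemma 5.9).
* **(F3)** The group $H^1(k,\operatorname{Pic}\overline X)$ is killed by $2$. If it is nonzero, there are a degree $2$ subscheme $\mathscr T\subset\mathscr S$ and $\varepsilon\in k^\times$ representing $\varepsilon_s$ for all $s\in\mathscr T$ (Corollary 5.2). If the quadrics above $\mathscr T$ have smooth points, then $X(k(\sqrt\varepsilon))\ne\emptyset$ (Lemma 5.10).
* **(F4)** For each $\gamma\in\operatorname{Br}X$ there is $\beta_\gamma\in\operatorname{Br}\mathcal G$ with $\beta_\gamma(y)=\operatorname{Cor}_{K_y/F}\gamma(x_y)$ for all $y\in\mathcal G^\circ(F)$ (Section 3).
* **(F5)** A quartic del Pezzo surface with a point over a number field is unirational, and its rational points are dense in its Brauer–Manin set [SS].

## 2. Secant lines to the universal torsor

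Let $X$ be a quartic del Pezzo surface over a field $F$, and suppose that it admits a universal torsor $\mathcal T$, which then has dimension $8$. Over $\overline F$, the ring of regular functions on $\mathcal T$ is the Cox ring of $\overline X$. The sections defining the sixteen lines span a Galois-stable subspace of this ring. They therefore give an $F$-morphism $p\colon\mathcal T\to\mathbb A^{16}$.

**Proposition 2.1** (cf. [TZ]). *The map $\operatorname{Sym}^2\mathcal T\to\mathbb A^{16}$ given by $\{x,x'\}\mapsto p(x)+p(x')$ is birational.*

*Proof.* We may assume $F$ algebraically closed. Both sides have dimension $16$, so it suffices to prove injectivity on a dense open set.

We first choose coordinates. Let $U=F^5$, with componentwise multiplication. For a suitable $\theta\in U$ with distinct entries, $X$ is the blow-up of $\mathbb P(U/\langle1,\theta\rangle)$ at the five coordinate points. The lines $l_{ij}$ joining these points are given by the coordinates of $1\wedge\theta\wedge h$. The conic through them is given by
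$$C(h)=1\wedge\theta\wedge\theta^2\wedge h\wedge\theta h.$$
On a dense open subset of $\mathcal T$, the sixteen functions are
$$\varphi_i,\qquad \frac{l_{ij}(h)}{\varphi_i\varphi_j},\qquad \frac{C(h)}{\prod_i\varphi_i},$$
where $\varphi\in(F^\times)^5$ and $h\in U/\langle1,\theta\rangle$. Put $n=\varphi h/\prod_i\varphi_i$. Then, up to signs,
$$p(\varphi,n)=\bigl(\varphi,\ \ \varphi\wedge\theta\varphi\wedge n,\ \ \varphi\wedge\theta\varphi\wedge\theta^2\varphi\wedge n\wedge\theta n\bigr).$$

For a general pair of points, the two subspaces $\langle\varphi,\theta\varphi,n\rangle$ meet in a line. We can thus write the pair as $p(\varphi,cn)$ and $p(\varphi',c'n)$, where $\varphi,\theta\varphi,\varphi',\theta\varphi',n$ is a basis of $U$.

Let $(u,\Omega,w)$ be their sum. Then $\Omega=\omega\wedge n$, where
$$\omega=c\,\varphi\wedge\theta\varphi+c'\varphi'\wedge\theta\varphi'\in\textstyle\bigwedge^2(U/Fn)$$
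is nondegenerate. Hence $\Omega$ determines the line $Fn$. Fixing $n$ on this line determines $\omega$.

Set
$$\sigma=c+c',\qquad \rho=cc'/\sigma,\qquad \chi=(c\varphi-c'\varphi')/\sigma .$$
Then
$$\varphi=\frac{c'}\sigma u+\chi,\qquad \varphi'=\frac c\sigma u-\chi,\qquad \omega=\rho\,u\wedge\theta u+\sigma\,\chi\wedge\theta\chi. \tag{2.1}$$
It follows that $\omega\wedge\omega=2\rho\,\omega\wedge u\wedge\theta u$. The left side is nonzero, so this determines $\rho$, and hence $\sigma\chi\wedge\theta\chi\wedge n$.

Put $D(x)=x\wedge\theta x\wedge\theta^2x\wedge n\wedge\theta n$. For a general pair, $D(\chi)\ne0$. The known subspace $\Pi=\langle\chi,\theta\chi,n\rangle$ then satisfies $\Pi\cap\theta^{-1}\Pi=F\chi$. Fix a generator $\chi_0$ of this line and write $\chi=m\chi_0$. Then $\tau=\sigma m^2$ is determined.

Expand $D(xu+y\chi_0)=\sum_{j=0}^3D_jx^{3-j}y^j$, so that $D_3\ne0$. By (2.1),
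$$w=c^2D(\varphi)+c'^2D(\varphi')=D_0\rho^2+D_2\rho\tau+D_3\,\tau\, m(c-c').$$
So $\eta=m(c-c')$ is determined. Multiplying $\sigma^2=(c-c')^2+4cc'$ by $m^2$ gives
$$\tau\sigma=\eta^2+4\rho\tau.$$
This determines $\sigma$, and therefore $m$ up to sign. Each sign determines $c,c',\varphi,\varphi'$, and changing the sign interchanges the two points. ∎

The $F$-points of $\operatorname{Sym}^2\mathcal T$ are therefore Zariski dense, which gives the following.

**Corollary 2.2.** *A quartic del Pezzo surface that admits a universal torsor has a point of degree at most $2$.*

## 3. Existence of quadratic points

*Proof of Theorem 1.2(1).* If $H^1(k,\operatorname{Pic}\overline X)\ne0$, the result follows from (F3). Assume that this group vanishes.

Let $N$ be the torus with character group $\operatorname{Pic}\overline X$. Let $e\in H^2(k,N)$ be the class of the extension
$$1\to\overline k^\times\to\overline k(X)^\times\to\operatorname{Div}\overline X\to\operatorname{Pic}\overline X\to0 .$$
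A universal torsor exists if and only if $e=0$ [Sk, §2.3].

At a place $v$, cup product with $e$ gives a map $H^0(k_v,\operatorname{Pic}\overline X)\to\operatorname{Br}k_v$. Its image is the kernel of $\operatorname{Br}k_v\to\operatorname{Br}X_{k_v}$, which is zero by (F2). Local duality for tori [Mi, §I.2] now shows that $e$ vanishes over every $k_v$.

By global duality [Mi, Theorem I.4.20], the locally trivial subgroup of $H^2(k,N)$ is dual to a subgroup of $H^1(k,\operatorname{Pic}\overline X)=0$. Thus $e=0$, and Corollary 2.2 applies. ∎

## 4. Weak approximation

### 4.1. Lines near a tangent line

**Lemma 4.1.** *Let $F$ be a local field with $X(F)\ne\emptyset$. There are $x\in X(F)$ and $t\in\mathbb P^1(F)$ with the following properties.*

1. *Every quadratic étale $F$-algebra occurs as $K_y$ for points $y\in\mathcal G_t^\circ(F)$ with $x_y$ arbitrarily close to $x$.*
2. *For all $t'$ near $t$, every such algebra occurs as $K_y$ for some $y\in\mathcal G^\circ_{t'}(F)$.*

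*Proof.* Choose $x\in X(F)$ off the sixteen lines. Each tangent line at $x$ lies on exactly one quadric of the pencil, and this defines a morphism $\mathbb P^1\to\mathbb P^1$ of degree $2$. So some $F$-rational tangent line $\ell=\langle x,w\rangle$ lies on a smooth quadric $\mathcal Q_t$.

Let $Q$ be the equation of another member of the pencil, with bilinear form $B$. Then $Q(x)=B(x,w)=0$ and $Q(w)\ne0$.

The variety of pointed lines on $\mathcal Q_t$ is smooth over $\mathcal Q_t$, and $X$ is a smooth divisor on $\mathcal Q_t$. We can therefore deform $\ell$ analytically to lines $\langle x(s),w(s)\rangle\subset\mathcal Q_t$ such that $Q(x(s))$ has a simple zero at $s=0$. The discriminant of $Q$ on these lines is
$$B(x(s),w(s))^2-Q(x(s))\,Q(w(s)),$$
which also has a simple zero. It thus takes every square class arbitrarily near $s=0$, proving (1).

Statement (2) follows because there are finitely many algebras, $K_y$ is locally constant, and $\pi$ is smooth above $t$. ∎

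Let $k_1/k$ be the splitting field of $\operatorname{Pic}\overline X$. Call $y\in\mathcal G^\circ(k)$ *good* if $K_y$ is a field not contained in $k_1$. For such $y$, restriction induces an isomorphism on $H^1(-,\operatorname{Pic}\overline X)$. Hence $\operatorname{Br}X$ generates $\operatorname{Br}X_{K_y}$ modulo constant classes.

**Lemma 4.2.** *If $\mathcal G_t^\circ(k)\neq\emptyset$, then the good points of $\mathcal G_t$ are dense in $\prod_v\mathcal G_t(k_v)$.*

*Proof.* We have $\mathcal G_t\simeq\mathbb P^3_k$. Over $\overline k$, the quadric $\mathcal Q_t$ contains a line that is tangent to $X$ and not contained in $X$. By the computation above, the double cover of $\mathcal G_t^\circ$ defined by the algebras $K_y$ is ramified there, so it is geometrically irreducible. Now apply Hilbert's irreducibility theorem with weak approximation [Ek] to this cover and to its twists by the quadratic subfields of $k_1$. ∎

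### 4.2. Proofs of Theorems 1.1 and 1.2(2)

In both cases $\mathcal G(k)\ne\emptyset$, by Theorem 1.2(1) or by assumption. So $X$ has a point over a quadratic field. By (F5), the corresponding Weil restriction is unirational. It dominates $\mathcal G$, so $\mathcal G^\circ(k)\neq\emptyset$, and Lemma 4.2 gives a good point $y_0$.

Choose a finite set $\Gamma\subset\operatorname{Br}X$ generating $\operatorname{Br}X/\operatorname{Br}_0X$. For Theorem 1.2(2) take $\Gamma=\emptyset$. Thus either $\Sigma$ or $\Gamma$ is empty.

Let $S\supset\Sigma$ be a finite set of places. Enlarge it so that every $\gamma\in\Gamma$ vanishes on $X(F)$ for all finite extensions $F/k_v$ with $v\notin S$.

Let $y_v$, for $v\in S\setminus\Sigma$, be the points to be approximated. After perturbing them, we may assume that they lie in $\mathcal G^\circ$. When $\Gamma\neq\emptyset$, the Brauer–Manin condition and (F4) give
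$$\sum_{v\in S}\operatorname{inv}_v\operatorname{Cor}\gamma(x_{y_v})=0\qquad(\gamma\in\Gamma). \tag{4.1}$$

*Step 1: change the quadric.* Put $K_0=K_{y_0}$. For $v\in S\setminus\Sigma$, take $x_v$ and $t_v$ as in Lemma 4.1. Choose $y'_v\in\mathcal G^\circ_{t_v}(k_v)$ with algebra $K_0\otimes k_v$ and with $x_{y'_v}$ close to $x_v$.

The points $x_{y'_v}$, together with $x_{y_0}$ at all other places, form an adelic point of $X_{K_0}$. Its pairing with $\gamma\in\Gamma$ is
$$\sum_{v\in S}\operatorname{inv}_v\,2\gamma(x_v).$$
This vanishes, because $2\gamma$ is constant, $\Sigma=\emptyset$, and places outside $S$ contribute nothing.

Since $y_0$ is good, this adelic point is orthogonal to $\operatorname{Br}X_{K_0}$. By (F5) we can approximate it by a $K_0$-point. The secant line of that point gives $y_1\in\mathcal G^\circ(k)$ with $\pi(y_1)$ close to $t_v$ for all $v\in S\setminus\Sigma$.

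*Step 2: change the field.* By Lemmas 4.1(2) and 4.2, the fiber through $y_1$ contains a good point $y_2$ whose field $K$ satisfies $K\otimes k_v\simeq K_{y_v}$ for all $v\in S\setminus\Sigma$.

*Step 3: approximate.* The points $x_{y_v}$ for $v\in S\setminus\Sigma$, together with $x_{y_2}$ elsewhere, form an adelic point of $X_K$. By (4.1) and the goodness of $y_2$, it is orthogonal to $\operatorname{Br}X_K$. Approximating it by a $K$-point using (F5) gives a point of $\mathcal G(k)$ close to each $y_v$. ∎

## 5. Brauer classes with a pole of degree 5

### 5.1. Descent

Let $L=k(\theta)$ be the residue field of the pole of $\alpha$. Let $f$ be the minimal polynomial of $\theta$, and let $\varepsilon\in L^\times$ represent the residue. By Faddeev's exact sequence, $\operatorname{Norm}_{L/k}\varepsilon$ is a square and
$$\alpha=\alpha(\infty)+\operatorname{Cor}_{L/k}(\varepsilon,T-\theta).$$
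Put $V=L(\sqrt\varepsilon)$ and $\mathrm N=\operatorname{Norm}_{V/L}$.

At almost all places we may replace $t_v$ by an element for which $t_v-\theta$ is a unit. The local invariants of the symbols $(\varepsilon,t_v-\theta)$ then sum to zero, since $\alpha(t_v)=0$. Class field theory gives $b\in L^\times$ such that $(\varepsilon,b)$ has these invariants. In particular,
$$\alpha(\infty)+\operatorname{Cor}(\varepsilon,b)=0.$$

For $a\in L$, define a quadratic form on the $10$-dimensional $k$-space $V$ by
$$q_a(z)=\operatorname{Tr}_{L/k}\bigl(ab\,\mathrm N(z)/f'(\theta)\bigr).$$
Let $W\subset\mathbb P(V)$ be given by $q_1=q_\theta=q_{\theta^2}=0$. By Euler's trace formulas, these equations say that $b\,\mathrm N(z)=\lambda-\mu\theta$ for some scalars $\lambda,\mu$.

A $k$-point of $W$ with $\mu\ne0$ gives $\alpha(\lambda/\mu)=0$. For each $v$ there is $z_v\in W(k_v)$ with $b\,\mathrm N(z_v)=t_v-\theta$. It therefore suffices to approximate the $z_v$.

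Over $\overline k$, the equations of $W$ become
$$\sum_i\theta_i^jx_iy_i=0\qquad(j=0,1,2).$$
At a singular point, at most two of the pairs $(x_i,y_i)$ are nonzero, and all products $x_iy_i$ vanish. So the singular locus has dimension $1$. It follows that $W$ is geometrically integral and that the $z_v$ are smooth points.

### 5.2. A split quadric containing $W$

**Lemma 5.1.** *There is $a_0\in k+k\theta+k\theta^2$ such that $q_{a_0}$ is hyperbolic.*

*Proof.* For $a\ne0$, the form $q_a$ has trivial signed discriminant. Transfer induces corestriction on Clifford invariants, so
$$c(q_a)=c(q_1)+\operatorname{Cor}(\varepsilon,a).$$

We first choose invertible elements $a_v\in L\otimes k_v$, almost all equal to $1$, such that $q_{a_v}$ is hyperbolic.

* If $\varepsilon$ is a square in $L\otimes k_v$, any choice works.
* Otherwise, if $v$ is finite, then $\operatorname{Cor}(\varepsilon,-)$ surjects onto $\operatorname{Br}(k_v)[2]$, so we can arrange $c(q_{a_v})=0$.
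* If $v$ is real, then $\varepsilon$ is negative at $0$, $2$ or $4$ real roots of $f$, and each of these contributes $\pm2$ to the signature. With four such roots, six sign patterns for $a_v$ give signature zero, and at most two of them have three sign changes. So in each case we can take $a_v$ to be a real polynomial in $\theta$ of degree at most $2$.

By reciprocity for $c(q_1)$, the invariants of the symbols $(\varepsilon,a_v)$ sum to zero. Hence some $b'\in L^\times$ agrees with every $a_v$ modulo norms from $V\otimes k_v$. The form $q_{b'}$ is hyperbolic by the Hasse–Minkowski theorem.

The condition $b'\mathrm N(z)\in k+k\theta+k\theta^2$ defines an intersection of two quadrics in $\mathbb P^9$. It has finitely many singular points, and it has smooth points at every real place. Choose a smooth hyperplane section with points at every real place. This section has points at all finite places by Demyanov's theorem [De], and it satisfies the Hasse principle by [CTSSD]. For a rational point $z$ on it, take $a_0=b'\mathrm N(z)$. ∎

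Complete $a_0$ to a basis $a_0,a_1,a_2$ of $k+k\theta+k\theta^2$. Let $O^+$ and $O^-$ be the two families of $5$-dimensional totally isotropic subspaces for $q_{a_0}$. Both are rational varieties of geometric Picard rank $1$.

For $\Lambda\in O^\pm$, put
$$X_\Lambda=W\cap\mathbb P(\Lambda)=\{q_{a_1}=q_{a_2}=0\}\subset\mathbb P(\Lambda).$$
By Kleiman's transversality theorem on the quadric $q_{a_0}=0$, this is a smooth quartic del Pezzo surface for general $\Lambda$.

**Lemma 5.2.** *For some $\Lambda_1\in O^+(k)$, the surface $X_{\Lambda_1}$ is smooth and has irreducible characteristic quintic.*

*Proof.* By Hilbert's irreducibility theorem, it suffices to show that the divisor
$$\Phi=\{\det((s_1q_{a_1}+s_2q_{a_2})|_\Lambda)=0\}\subset\mathbb P^1\times O^+$$
is geometrically integral. We work over $\overline k$.

Fix $s$ and put $a=s_1a_1+s_2a_2$. The ratio $a/a_0$ takes each value at no more than two roots of $f$. So the singular locus of $q_{a_0}=q_a=0$ has dimension at most $3$, and $q_a$ is nondegenerate on a general $\Lambda$. Thus $\Phi$ has no component of the form $\{s\}\times O^+$.

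Every component of $\Phi$ is therefore ample on the fibers of $\mathbb P^1\times O^+\to\mathbb P^1$. It is now enough to find a projective space in $\{(1:0)\}\times O^+$ on which $\Phi$ restricts to an integral divisor.

Fix a general $\Lambda\in O^-$. Each hyperplane $H\subset\Lambda$ lies in a unique $\Lambda_H\in O^+$, and these subspaces form a $\mathbb P^4$. Write $V=\Lambda\oplus\Lambda^*$ with both summands isotropic. For $H=y^\perp$ we then have $\Lambda_H=H\oplus\overline ky$.

Let $q_{a_1}$ have matrix $\begin{pmatrix}A&B\\B^{\mathsf T}&C\end{pmatrix}$, with $A$ invertible. Taking a Schur complement shows that the restriction of $\Phi$ is the quartic $M_1^2-M_0M_2=0$, where
$$M_0=y^{\mathsf T}A^{-1}y,\qquad M_1=y^{\mathsf T}A^{-1}By,\qquad M_2=y^{\mathsf T}(B^{\mathsf T}A^{-1}B-C)y .$$

The element $\theta'=a_1/a_0$ generates $L$, since $[L:k]$ is prime. We need two observations.

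* The form $c^2M_0-2cM_1+M_2$ is, up to sign, the Schur complement of $A$ in $q_{a_1}-cq_{a_0}$. So it has rank $3$ when $c$ is one of the five conjugates of $\theta'$.
* The substitution $y=Ax$ identifies the pencil $\langle M_0,M_1\rangle$ with the restriction of $\langle q_{a_0\theta'},q_{a_0\theta'^2}\rangle$ to $\Lambda$. This pencil has smooth base locus, by the argument used for $W$ with $\theta'$ in place of $\theta$. So all its members have rank at least $4$.

It follows that $M_2\notin\langle M_0,M_1\rangle$, and that $M_1$ is irreducible in $\overline k[y]/(M_0)$. This ring is factorial because $M_0$ has rank $5$. A nontrivial factorization of the quartic must therefore have the form
$$M_1^2-M_0M_2=(M_1+\lambda M_0)(M_1+\mu M_0).$$
This would put $M_2$ in $\langle M_0,M_1\rangle$, a contradiction. ∎

### 5.3. Proof of Theorem 1.3

Let $S$ be the set of places at which we approximate. The Galois group of the quintic of $X_{\Lambda_1}$ contains a $5$-cycle. So there is a place $v_0\notin S$ at which this quintic remains irreducible and $X_{\Lambda_1}$ has a point.

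Choose $\Lambda\in O^-(k)$ with $X_\Lambda$ smooth, and close at $v_0$ to a subspace meeting $\Lambda_1$ in dimension $4$. For a hyperplane $H\subset\Lambda$, write $X_H=X_{\Lambda_H}$. There is then a nonempty open set $U_{v_0}\subset\mathbb P^4(k_{v_0})$ on which $X_H$ is smooth, has a local point, and has irreducible quintic.

Enlarge $S$ to contain all places other than $v_0$ at which $X_\Lambda$ has no point. Every $z\in W\setminus\mathbb P(\Lambda)$ lies on $X_H$ for $H=\Lambda\cap z^\perp$. After perturbing the $z_v$, we obtain for each $v\in S$ a nonempty open set $U_v\subset\mathbb P^4(k_v)$ on which $X_H$ is smooth and has a point close to $z_v$.

To handle the remaining places, note that $X_H$ contains the hyperplane section $D_H=X_\Lambda\cap\mathbb P(H)$. This curve is geometrically integral unless it contains a line or a conic, which happens only in codimension at least $2$ in $\mathbb P^4$. By weak approximation, there is a $k$-line $m\subset\mathbb P^4$ that avoids this locus and meets every $U_v$.

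For almost all $v$, the Lang–Weil estimates and Hensel's lemma give $D_H(k_v)\ne\emptyset$ for every $H\in m(k_v)$. At each of the finitely many other places outside $S\cup\{v_0\}$, the set $X_\Lambda(k_v)$ is Zariski dense. So $D_H(k_v)\ne\emptyset$ on a nonempty open subset of $m(k_v)$.

Weak approximation on $m$ now gives $H\in m(k)$ lying in all these open sets. The surface $X_H$ is smooth and everywhere locally soluble, and its quintic is irreducible. By (H) it has a rational point. By (F3) its Brauer group consists of constant classes, so (F5) gives a rational point close to $z_v$ for each $v\in S$. ∎

## 6. Complements and remarks

### 6.1. Isotropy is weaker than solubility

Consider over $\mathbb Q_5$ the surface from [CV1, §7.1], given by
$$Q_0=-55x_1^2+2x_1x_2+x_3^2+5x_4^2,\qquad Q_\infty=33x_0^2-5x_1^2-x_2^2+10x_3x_4 .$$
Reduction modulo $5$ and then modulo $25$ shows that it has no $\mathbb Q_5$-point. It is nevertheless isotropic, as we check for each singular member $Q_0+tQ_\infty$.

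* At $t=0$, the form contains a hyperbolic plane.
* At $5t^2=1$, it contains $\langle1,-55\rangle$, which is isotropic over $\mathbb Q_5(t)$.
* At $5t^2+55t=1$, it contains $t\langle33,-1,275\rangle$, which is also isotropic over $\mathbb Q_5(t)$.

### 6.2. Surfaces that are not isotropic

The hypothesis of Theorem 1.2(1) cannot be dropped, since the surfaces of [CV2] have no quadratic point. More generally, a singular quadric without smooth points has an anisotropic rank $4$ form over some completion, necessarily of square discriminant. Over that completion, a nonzero Brauer class dies on $X$. Hence $X$ has no universal torsor, and the construction of Section 2 is unavailable.
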